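\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{lem}{Lemma}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\huge The Gaussian Envelope:\\ \LARGE Sharp Regret and Maximal Surprise in Every Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online linear optimization, following a regularized leader is known to be optimal up to a constant factor. This paper removes the factor. To every compact convex decision set in a $d$-dimensional normed space I attach a \textit{Gaussian envelope}, the smallest concave function $W\geq0$ that satisfies $WW''\leq-1$ along every line. With $\kappa=\max W$, a regularizer built from $W$ guarantees regret at most $\kappa(\sqrt T+1)$ over $T$ rounds, and no algorithm guarantees less than $\kappa(\sqrt T-2d-4)$. The same function extends the Mertens--Zamir theorem to every dimension and norm: the maximal variation of a martingale started at $p$ is $\sqrt T\,W(p)+O(1)$. For the Euclidean norm the error is free of the dimension. This determines the maximal surprise of Ely, Frankel and Kamenica to within $2$, for every number of states, prior and horizon.
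\end{abstract}

\newpage
\begin{flushright}
\textit{``It is difficult to make predictions, especially about the future.''}\\
--- Danish saying
\end{flushright}

\section{Introduction}

A decision maker who always copies the best performer of the past is easy to exploit. Two nearly tied alternatives are enough to make her switch back and forth, each time one period too late. The standard remedy is \textit{regularization}: she adds to past performance a concave bonus that keeps her choice from moving too quickly. The resulting rule, known as \textit{follow the regularized leader}, includes multiplicative weights and lazy gradient descent as special cases.

This paper asks whether anything is lost by using such a rule. The learner chooses from a convex set, an adversary chooses linear gains from the unit ball of a norm, and the learner's regret is her shortfall relative to the best fixed choice. For symmetric decision sets, \citet{SST} show that regularization is optimal up to a logarithmic factor, and \citet{GSJ} reduce the loss to a constant factor. That factor multiplies a quantity of order $\sqrt T$, so it leaves room for an unbounded gap. The leading constant of minimax regret has instead been studied one geometry at a time.

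The difficulty is a tradeoff between the curvature of the bonus and its height. Curvature stabilizes the choice, while height biases it. The usual analysis demands the same curvature everywhere. I show that the right requirement is local: at each point, the curvature should be at least the reciprocal of the height. I call the lowest function that meets this requirement the \textit{Gaussian envelope} of the decision set. It resembles a concave envelope in which chords have been replaced by arches of the Gaussian isoperimetric profile.

The main result is that this one function determines minimax regret up to an additive constant. If $\kappa$ is its maximum, a regularized leader guarantees $\kappa(\sqrt T+1)$, and an adversary who tosses one fair coin per round forces $\kappa(\sqrt T-2d-4)$. Neither bound requires a formula for the envelope or any smoothness of the decision set or the norm.

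The envelope also answers a question about the gradual disclosure of information. \citet{MZ} found how far a martingale in $[0,1]$ can travel in $T$ steps. \citet{EFK} interpret this distance as the \textit{surprise} of an audience, and they confine their analysis of surprise to two states. I show that in any dimension the answer is $\sqrt T$ times the envelope at the prior, up to a bounded error. For Euclidean surprise, the bound on the error does not grow with the number of states.

\subsection{Literature}

The closest work on regularization is \citet{SST} and \citet{GSJ}. Both obtain regularizers of uniform curvature, and both lose a multiplicative factor. Here the factor is one, and the decision set need not be symmetric. \citet{GSJ} also give an algorithm that computes their regularizer. I make no claim about computation.

A second group of papers finds sharp constants in particular geometries, including two experts \citep{Cover}, the Euclidean ball \citep{ABRT} and the cube \citep{MA}. For a fixed number of experts, \citet{DK} characterize the limit of the rescaled game by a degenerate parabolic equation. Explicit solutions and strategies are available for few experts \citep{GPS,ABG,BEZ}, and \citet{KKW} turn smooth sub- and supersolutions into finite-horizon bounds. The Brownian control problem used below is the general form of that limit. The new element is an error bounded in $T$, obtained without estimates on third derivatives. I know of no published bound of this order for an arbitrary number of experts.

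The third connection is to the maximal variation of martingales. \citet{DeMeyer} explains the Mertens--Zamir theorem through duality and the central limit theorem. \citet{Gensbittel} identifies multidimensional limits with covariance control problems, and \citet{Neyman} gives entropy bounds. The link between regret and martingales is developed by \citet{AABR}. Relative to these papers, I add the description of the limit as an envelope and the explicit finite-horizon bounds.

Two proof devices have well-known origins. Smoothing a discrete scheme in order to compare it with its limit goes back to \citet{Krylov} and \citet{BJ}. The auxiliary functions in Appendices~\ref{app.step} and~\ref{app.euclid} follow the special-function method of \citet{Burkholder}.

\bigskip
Section~\ref{sec.model} sets up the two problems. Section~\ref{sec.learning} introduces the envelope and solves the learning problem. Section~\ref{sec.surprise} turns to variation and surprise. Section~\ref{sec.role} examines two features of the bounds, and Section~\ref{sec.conclusion} closes. All proofs are in the Appendix.

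\section{The Model}
\label{sec.model}

Fix a norm $\|\cdot\|$ on $\R^d$. Let $\|\cdot\|_*$ be its dual and $B=\{g:\|g\|_*\leq1\}$. Let $K\subset\R^d$ be compact and convex with more than one point, and write $h(x)=\max_{p\in K}\ip xp$.

\subsection{Learning Environment}

\textbf{The timing.} A learner (``she'') faces an adversary (``he'') for a known number $T\geq1$ of rounds. In round $t$ she chooses $p_t\in K$. She then observes his gain vector $g_t\in B$ and earns $\ip{g_t}{p_t}$. The cumulative gain vector is $x_t=g_1+\dots+g_t$, with $x_0=0$.

\textbf{The objective.} Her regret is
\[
h(x_T)-\sum_{t=1}^T\ip{g_t}{p_t}.
\]
The \textit{minimax regret} $\Reg_T$ is the infimum, over her possibly randomized strategies, of the largest expected regret across gain sequences.

\begin{remark}[Experts]
\label{rem.experts}
Prediction with $n$ experts and gains in $[0,1]$ is the case in which $K$ is the probability simplex in $\R^n$ and the norm is $\ell^1$. Rescaling the gains to $[-1,1]$ doubles the regret, so the minimax regret of that problem is $\Reg_T/2$.
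\end{remark}

\subsection{Belief Martingales}

For $p\in K$, the \textit{maximal variation} is
\[
S_T(p)=\sup\ \E\sum_{t=1}^T\|\mu_t-\mu_{t-1}\|,
\]
where the supremum runs over $K$-valued martingales with $\mu_0=p$. When $K$ is a simplex, these are the belief processes that a sender can induce from the prior $p$. With the Euclidean norm, $S_T(p)$ is the maximal surprise in the baseline specification of \citet{EFK}.

\section{Optimal Learning under an Arbitrary Norm}
\label{sec.learning}

\subsection{The Curvature Constraint}

A \textit{section} of a function $w$ on $K$ is a function $y(s)=w(p+s\xi)$, $s\in[0,\ell]$, where $\|\xi\|=1$, $\ell>0$, and the segment lies in $K$.

\begin{definition}[Admissible functions]
A function $w:K\to[0,\infty)$ is \textit{admissible} if it is upper semicontinuous and concave, and every section satisfies $y\,y''\leq-1$ almost everywhere.
\end{definition}

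Let $I(p)$ be the standard normal density evaluated at its $p$-quantile. Then $II''=-1$, and the constraint holds with equality along the arches $s\mapsto LI((s-s_0)/L)$. Admissibility asks every section to bend at least as much as these arches.

The lowest admissible function comes from a continuous-time adversary. Let $\beta$ be a one-dimensional Brownian motion, and define
\begin{equation}
\label{eq.u}
u(\tau,x)=\sup_v\ \E\,h\Big(x+\int_0^\tau v_s\,d\beta_s\Big),
\end{equation}
where $v$ ranges over progressively measurable $B$-valued processes.

\begin{lemma}[The smallest admissible function]
\label{lemma.envelope}
The function
\begin{equation}
\label{eq.W}
W(p)=\inf_{x\in\R^d}\big[u(1,x)-\ip xp\big],\qquad p\in K,
\end{equation}
is admissible, and $W\leq w$ for every admissible $w$.
\end{lemma}
\begin{proof}
Given in Appendix~\ref{app.envelope}.
\end{proof}

\begin{definition}[Gaussian envelope]
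The function $W$ is the \textit{Gaussian envelope} of $K$. Its \textit{height} is $\kappa=\max_KW$.
\end{definition}

For $K=[0,1]$ with the absolute value, the constant control $v=1$ is optimal in \eqref{eq.u}. This gives $W=I$ and $\kappa=1/\sqrt{2\pi}$.

\subsection{Main Result: Following the Envelope-Regularized Leader}

For integers $k\geq0$ and $z\in[0,\kappa]$, let
\begin{equation}
\label{eq.psi}
\psi_k(z)=(\sqrt k+1)\,z+\tfrac14\,z\log(\kappa/z),\qquad \psi_k(0)=0.
\end{equation}

\begin{definition}[Envelope-regularized leader]
The \textit{envelope-regularized leader} is the strategy
\[
p_t\in\arg\max_{p\in K}\ \big[\ip{x_{t-1}}{p}+\psi_{T-t}(W(p))\big].
\]
\end{definition}

The bonus is the envelope multiplied by the square root of the remaining time, plus a bounded correction that is the same in every round.

\begin{proposition}[Sharp minimax regret]
\label{prop.regret}
The envelope-regularized leader has regret at most $\kappa(\sqrt T+1)$ against every gain sequence. Moreover,
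\[
\kappa(\sqrt T-2d-4)\ \leq\ \Reg_T\ \leq\ \kappa(\sqrt T+1).
\]
\end{proposition}
\begin{proof}
Given in Appendix~\ref{app.main}.
\end{proof}

No algorithm can therefore improve on this guarantee by more than $(2d+5)\kappa$, however long the game lasts. By Remark~\ref{rem.experts}, the result covers the experts problem.

\begin{corollary}[Any number of experts]
For every $n\geq2$ there is a constant $C_n$ such that, for all $T$, the minimax regret with $n$ experts lies between $C_n(\sqrt T-2n-4)$ and $C_n(\sqrt T+1)$.
\end{corollary}

\subsection{How the Envelope Balances Stability and Bias}

The upper bound rests on a comparison within a single round. A new gain vector can favor an alternative $q$ over the current choice $p$ by at most $\|q-p\|$. The next lemma bounds the part of this advantage that survives regularization.

\begin{lemma}[The cost of one round]
\label{lemma.step}
Let $w$ be admissible with maximum $\kappa_w$. Let $\psi$ be continuous on $[0,\kappa_w]$ and twice continuously differentiable on $(0,\kappa_w]$, with
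\[
\psi'(z)\geq a,\qquad \psi''(z)\leq-\lambda/z,
\]
where $a,\lambda>0$ and $16a\lambda>1$. If $p$ maximizes $\ip x\cdot+\psi\circ w$ on $K$, then for every $q\in K$,
\[
\ip xq+\psi(w(q))+\|q-p\|\ \leq\ \ip xp+\psi(w(p))+\frac{w(p)}{2a-1/(8\lambda)}.
\]
\end{lemma}
\begin{proof}
Given in Appendix~\ref{app.step}.
\end{proof}

The cost of a round is proportional to the height of the bonus at the point actually chosen. For $\psi_k$, it is $W(p)/(2\sqrt k+1)$. Meanwhile, as the remaining time falls from $k+1$ to $k$, the bonus at that point falls by $(\sqrt{k+1}-\sqrt k)W(p)$. The second amount covers the first at every $p$, so total regret is at most the largest initial bonus.

The logarithmic term in \eqref{eq.psi} guards against one danger. The adversary may push the learner toward points where the envelope is higher and hence allowed to be flatter. The logarithm supplies extra curvature in precisely the directions along which the height changes.

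\subsection{A Fair-Coin Adversary}

For the lower bound, let the adversary pick a direction $v\in B$ in each round and play $v$ or $-v$ with equal probability. The learner's expected gain is then zero. Starting from $x$ with $k$ rounds left, the largest expected terminal value of $h$ is $H_k(x)$, where
\begin{equation}
\label{eq.H}
H_0=h,\qquad H_{k+1}(x)=\max_{v\in B}\ \tfrac12\big[H_k(x+v)+H_k(x-v)\big].
\end{equation}

\begin{lemma}[Fair coins suffice]
\label{lemma.coins}
For all $T\geq1$ and $x\in\R^d$, $H_T(x)\geq u(T,x)-(2d+4)\kappa$.
\end{lemma}
\begin{proof}
Given in Steps 3 and 4 of Appendix~\ref{app.envelope}.
\end{proof}

The Brownian adversary can revise his direction continuously, whereas the coin-tossing adversary must hold it for a full round. The lemma shows that this flexibility has bounded value. Smoothing $H_k$ at scale $R$ makes it a supersolution of the Brownian problem, at a cost of order $\sqrt T/R^2$. Removing the smoothing costs order $R^2/\sqrt T$. Both costs are bounded when $R$ is of order $T^{1/4}$.

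\section{Maximal Variation and Surprise}
\label{sec.surprise}

The height of the envelope governs regret. Its value at each point governs how far a martingale started there can travel.

\begin{proposition}[Maximal variation]
\label{prop.variation}
For every norm, every $p\in K$ and every $T\geq1$,
\[
\sqrt T\,W(p)-(2d+4)\kappa\ \leq\ S_T(p)\ \leq\ \psi_T(W(p))\ \leq\ \sqrt T\,W(p)+\kappa.
\]
The lower bound is met by a martingale that, after its first step, moves according to one fair coin per period.
\end{proposition}
\begin{proof}
Given in Appendix~\ref{app.main}.
\end{proof}

For $K=[0,1]$, this recovers the Mertens--Zamir limit $S_T(p)/\sqrt T\to I(p)$. In high dimension, however, the lower bound is informative only for long horizons. For the Euclidean norm, a different argument removes this limitation.

\begin{proposition}[Dimension-free Euclidean bounds]
\label{prop.euclid}
If the norm is Euclidean, then for every $p\in K$ and $T\geq1$,
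\[
S_T(p)\ \geq\ (\sqrt{T+4}-2)\,W(p)-W(p)\log\frac{\kappa}{W(p)}\ \geq\ \sqrt T\,W(p)-2\kappa,
\]
and $\Reg_T\geq\kappa(\sqrt T-2)$.
\end{proposition}
\begin{proof}
Given in Appendix~\ref{app.euclid}.
\end{proof}

On the Euclidean simplex, $\sqrt{1-\|p\|^2}$ is admissible. Up to a shift of $s$, its sections have the form $y=\sqrt{r^2-s^2}$, and hence $yy''=-r^2/y^2\leq-1$. Lemma~\ref{lemma.envelope} then gives $\kappa\leq1$, and the two propositions yield the following.

\begin{corollary}[Surprise with many states]
For every number of states, every prior $p$ and every horizon $T$, maximal surprise satisfies
\[
\sqrt T\,W(p)-2\ \leq\ S_T(p)\ \leq\ \sqrt T\,W(p)+1.
\]
\end{corollary}

\section{The Role of the Correction Term and of Dimension}
\label{sec.role}

The bonus in \eqref{eq.psi} has two terms, whereas the textbook algorithm uses one regularizer and varies only its weight. That restriction does not affect the leading constant.

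\begin{proposition}[A single regularizer]
\label{prop.single}
Fix $\gamma\in(0,1)$ and let $\Omega=\kappa^\gamma W^{1-\gamma}/(1-\gamma)$. The strategy
\[
p_t\in\arg\max_{p\in K}\ \big[\ip{x_{t-1}}p+(\sqrt{T-t}+\gamma^{-1/2})\,\Omega(p)\big]
\]
has regret at most $\kappa(\sqrt T+\gamma^{-1/2})/(1-\gamma)$.
\end{proposition}
\begin{proof}
Given in Appendix~\ref{app.single}.
\end{proof}

Choosing $\gamma=T^{-1/3}$ gives regret $\kappa\sqrt T\,(1+O(T^{-1/3}))$.

The dependence on dimension in Proposition~\ref{prop.regret}, by contrast, cannot be dropped for general norms. In the experts problem, an adversary who draws independent signs shows that $\kappa=\lim\Reg_T/\sqrt T$ is at least the expected maximum of $n$ independent standard normals. This diverges with $n$, while $\Reg_T\leq2T$. Hence no inequality $\Reg_T\geq\kappa(\sqrt T-C)$ holds with an absolute constant $C$. I do not claim that linear dependence on $d$ is the best possible.

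\section{Conclusion}
\label{sec.conclusion}

Two conclusions follow from the analysis. First, regularization costs nothing at the leading order: for every decision set and every norm, a regularized leader is minimax up to a constant that does not grow with the horizon. Second, the function that regularizes optimally also measures how far beliefs can be made to move, with any number of states.

The results rely on a known horizon and a symmetric set of gains. They characterize the envelope without giving it in closed form. The characterization can nevertheless be used directly, since any admissible function yields an algorithm and a regret bound, and the smallest one yields the sharp constant.

\newpage
\appendix
\part*{Appendix}

\section{Proofs}

The following restatement of the curvature constraint is used several times. Write
\[
\overline D^2y(s)=\limsup_{r\to0}\frac{y(s+r)+y(s-r)-2y(s)}{r^2}.
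\]

\begin{lem}
\label{lem.local}
For a bounded, lower semicontinuous $y:[0,\ell]\to[0,\infty)$, the following are equivalent.
\begin{itemize}
\item[(a)] $y$ is concave and $yy''\leq-1$ almost everywhere.
\item[(b)] On every subinterval, $y(s)+s^2/(2M)$ is concave whenever $M$ exceeds the supremum of $y$ there.
\item[(c)] $\overline D^2y(s)\leq-1/M$ for every interior $s$ and every $M>y(s)$.
\end{itemize}
\end{lem}
\begin{proof}
Under (a), the singular part of the distributional second derivative is nonpositive, which gives (b). Under (b), $y$ is concave and hence continuous in the interior, so short subintervals give (c). Under (c), $y$ minus an affine function has no interior local minimum. By lower semicontinuity, $y$ then lies above each of its chords and is concave. Applying (c) at points of twice differentiability gives (a).
\end{proof}

Sections of a finite, upper semicontinuous concave function are continuous. Sections of an admissible function are also positive in the interior, and therefore its maximum is positive.

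\subsection{Proof of Lemma \ref{lemma.step} and the Upper Bounds}
\label{app.step}

\noindent\textbf{Step 1:} The one-round inequality.

\medskip
Assume $q\neq p$. Put $\ell=\|q-p\|$, $\xi=(q-p)/\ell$, $y(s)=w(p+s\xi)$, and
\[
F(s)=\ip x{p+s\xi}+\psi(y(s)).
\]
The function $F$ is continuous and concave on $[0,\ell]$, with its maximum at $0$. Thus $\zeta=-F'_+$ is nonnegative and nondecreasing on $(0,\ell)$. Almost everywhere,
\[
\zeta'=-\psi'(y)y''-\psi''(y)(y')^2\ \geq\ \frac{a+\lambda(y')^2}{y}.
\]
Let $c=1/(2a-1/(8\lambda))$ and $\Gamma=c\,y\,(1-\zeta)_+^2$. At almost every point where $\zeta<1$,
\[
-\Gamma'=c(1-\zeta)\big[2y\zeta'-(1-\zeta)y'\big]\geq c(1-\zeta)\big[2a+2\lambda(y')^2-|y'|\big]\geq1-\zeta.
\]
On the interval where $\zeta\geq1$, $\Gamma$ vanishes. The function $\Gamma$ is the product of a positive, locally Lipschitz function and a nonincreasing one, so the singular part of its derivative is nonpositive. Consequently,
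\[
F(\ell)+\ell-F(0)\leq\int_0^\ell(1-\zeta)_+\,ds\leq\Gamma(0+)\leq c\,w(p).
\]
This proves Lemma~\ref{lemma.step}.

\bigskip
\noindent\textbf{Step 2:} The regret bound for an arbitrary admissible function.

\medskip
Let $w$ be admissible, and define $\psi_k$ by \eqref{eq.psi} with $\kappa_w$ in place of $\kappa$. Put
\[
f_k=\psi_k\circ w,\qquad \Phi_k(x)=\max_{p\in K}\big[\ip xp+f_k(p)\big].
\]
Each $f_k$ is nonnegative, concave and upper semicontinuous. Since $z\log(\kappa_w/z)\leq\kappa_w-z$,
\begin{equation}
\label{eq.fk}
f_k\leq\sqrt k\,w+\kappa_w.
\end{equation}
Lemma~\ref{lemma.step} applies with $a=\sqrt k+3/4$ and $\lambda=1/4$, for which
\[
c=\frac1{2\sqrt k+1}\leq\sqrt{k+1}-\sqrt k.
\]
Hence, if $p$ attains $\Phi_k(x)$,
\begin{equation}
\label{eq.step}
\ip xq+f_k(q)+\|q-p\|\leq\ip xp+f_{k+1}(p)\qquad\text{for all }q\in K.
\end{equation}
Because $\ip g{q-p}\leq\|q-p\|$ for $g\in B$, this implies
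\begin{equation}
\label{eq.potential}
\Phi_k(x+g)-\ip gp\leq\Phi_{k+1}(x)\qquad\text{for all }g\in B.
\end{equation}
If $p_t$ attains $\Phi_{T-t}(x_{t-1})$, summing \eqref{eq.potential} and using $h\leq\Phi_0$ gives
\begin{equation}
\label{eq.regretupper}
h(x_T)-\sum_{t=1}^T\ip{g_t}{p_t}\leq\Phi_T(0)\leq\kappa_w(\sqrt T+1).
\end{equation}
Averaging \eqref{eq.potential} over $g=\pm v$ also gives, by induction,
\begin{equation}
\label{eq.Hupper}
H_k\leq\Phi_k\qquad\text{for all }k\geq0.
\end{equation}

\bigskip
\noindent\textbf{Step 3:} The variation bound for an arbitrary admissible function.

\medskip
Let $\mu$ be a $K$-valued random variable with mean $p$. Choose $\theta\in B$ measurably with $\ip\theta{\mu-p}=\|\mu-p\|$, and put $m=\E\theta$. Fix $x$, and let $p'$ attain $\Phi_k(x-m)$. Then
\[
\E\|\mu-p\|=\E\ip\theta{\mu-p'}+\ip m{p'-p}\leq\E\|\mu-p'\|+\ip m{p'-p}.
\]
Applying \eqref{eq.step} at $x-m$ with $q=\mu$ and taking expectations gives
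\[
\ip{x-m}p+\E f_k(\mu)+\E\|\mu-p'\|\leq\ip{x-m}{p'}+f_{k+1}(p').
\]
Together, these inequalities yield
\[
\E\|\mu-p\|+\E f_k(\mu)\leq\Phi_{k+1}(x)-\ip xp.
\]
By the Fenchel--Moreau theorem, the infimum of the right-hand side over $x$ is $f_{k+1}(p)$. Apply this to the conditional law of each step of a martingale and sum. Since $f_0\geq0$,
\begin{equation}
\label{eq.Supper}
S_T(p)\leq f_T(p)\leq\sqrt T\,w(p)+\kappa_w.
\end{equation}

\subsection{Proof of Lemmas \ref{lemma.envelope} and \ref{lemma.coins}}
\label{app.envelope}

Here $W$ is defined by \eqref{eq.W}, and $\kappa=\max_KW$. Minimality is proved in the last step and is not used before it.

\bigskip
\noindent\textbf{Step 1:} Basic properties of the Brownian value.

\medskip
The function $u(\tau,\cdot)$ is convex and Lipschitz, and $h\leq u(1,\cdot)\leq h+C$ for some constant $C$. The infimum in \eqref{eq.W} is therefore finite and nonnegative on $K$, and equals $-\infty$ outside $K$. It is concave and upper semicontinuous. Brownian scaling gives $u(\tau,x)=\sqrt\tau\,u(1,x/\sqrt\tau)$, so the Fenchel--Moreau theorem yields
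\begin{equation}
\label{eq.dual}
u(\tau,x)=\max_{p\in K}\big[\ip xp+\sqrt\tau\,W(p)\big],\qquad\tau\geq0.
\end{equation}
In particular,
\begin{equation}
\label{eq.time}
0\leq u(\tau',x)-u(\tau,x)\leq\kappa(\sqrt{\tau'}-\sqrt\tau)\qquad\text{for }\tau'\geq\tau.
\end{equation}
The controller may hold a constant $v\in B$ for time $\sigma$ and then continue almost optimally. Hence
\begin{equation}
\label{eq.dpp}
\E\,u(\tau,x+v\beta_\sigma)\leq u(\tau+\sigma,x).
\end{equation}
The continuation can be selected on a countable partition of $\R^d$, because the payoffs of all controls share one Lipschitz constant in the starting point.

\bigskip
\noindent\textbf{Step 2:} $W$ is admissible.

\medskip
Write $U=u(1,\cdot)$, and let $U_{vv}$ be its second derivative in direction $v\in B$. As $\sigma\downarrow0$, the quotient $[\E U(x+v\beta_\sigma)-U(x)]/\sigma$ converges to $U_{vv}/2$ in the sense of distributions. By convexity, \eqref{eq.time} and \eqref{eq.dpp}, we have $0\leq U_{vv}\leq\kappa$. Thus $U$ has a Lipschitz gradient, and
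\[
m(x)=U(x)-\ip x{\nabla U(x)}
\]
is continuous. By scaling, $[u(1+\sigma,x)-U(x)]/\sigma$ converges to $m(x)/2$, and it is bounded by \eqref{eq.time}. A second use of \eqref{eq.dpp} gives $U_{vv}\leq m$ almost everywhere. Integrate along almost every line in direction $v$ and pass to the limit by continuity. For every $x$, every $M>m(x)$ and all sufficiently small $|r|$, we obtain
\begin{equation}
\label{eq.smooth}
U(x+rv)\leq U(x)+r\ip v{\nabla U(x)}+Mr^2/2.
\end{equation}

Let $p$ lie in the relative interior of $K$, and let $-x$ be a supergradient of $W$ at $p$. Then $p$ attains \eqref{eq.dual} at $(1,x)$, so $\nabla U(x)=p$ and $m(x)=W(p)$. Given a unit vector $\xi$, choose $v\in B$ with $\ip v\xi=1$. Use the point $x+(s/M)v$ in \eqref{eq.W} and apply \eqref{eq.smooth}. For $M>W(p)$ and small $|s|$ with $p+s\xi\in K$,
\[
W(p+s\xi)\leq W(p)-s\ip x\xi-\frac{s^2}{2M}.
\]
Every section in the relative interior thus satisfies condition (c) of Lemma~\ref{lem.local}, and hence condition (b).

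For an arbitrary segment, contract it by the factor $1-\varepsilon$ toward a relative interior point. As $\varepsilon\downarrow0$, the values of $W$ converge pointwise. By upper semicontinuity, any $M$ above the maximum of $W$ on the original segment is eventually above its maximum on the contracted one. Condition (b) therefore passes to the limit, and $W$ is admissible.

Combining \eqref{eq.fk}, \eqref{eq.Hupper} and \eqref{eq.dual}, we now have
\begin{equation}
\label{eq.Hu}
H_k(x)\leq u(k,x)+\kappa\qquad\text{for all }k\geq0\text{ and }x.
\end{equation}

\bigskip
\noindent\textbf{Step 3:} A smoothed fair-coin value dominates the Brownian value.

\medskip
By John's theorem, there is a Euclidean norm $|\cdot|$ with $|v|\leq\|v\|_*\leq\sqrt d\,|v|$ for all $v$. Let $Z$ be a standard Gaussian vector for this norm, and let $N_\tau$ be an independent Poisson variable with mean $\tau$. For $R>0$, define
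\[
\bar H(\tau,x)=\E\,H_{N_\tau}(x+RZ).
\]
Each $H_k$ is convex, has the Lipschitz constant of $h$, and exceeds $h$ by at most a constant times $k$. The sequence is nondecreasing in $k$. Thus $\bar H$ is of class $C^{1,2}$ with bounded spatial gradient. Differentiating the Poisson weights and using \eqref{eq.H}, we find for every $v\in B$ that
\begin{align*}
\partial_\tau\bar H(\tau,x)&=\E\big[(H_{N_\tau+1}-H_{N_\tau})(x+RZ)\big]\\
&\geq\tfrac12\big[\bar H(\tau,x+v)+\bar H(\tau,x-v)\big]-\bar H(\tau,x)\\
&=\tfrac12\int_{-1}^1(1-|s|)\,\bar H_{vv}(\tau,x+sv)\,ds.
\end{align*}
By convexity, $\bar H_{vv}(\tau,\cdot)$ is the convolution of a nonnegative measure with the density $\varphi$ of $RZ$. Since $|v|\leq1$, this density satisfies
\[
\varphi(z+sv)+\varphi(z-sv)\geq2e^{-s^2/(2R^2)}\varphi(z).
\]
The weight $1-|s|$ is a probability density with second moment $1/6$. Jensen's inequality therefore gives
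\[
\partial_\tau\bar H\geq\tfrac\rho2\,\bar H_{vv}\quad\text{for all }v\in B,\qquad\text{where }\rho=e^{-1/(12R^2)}.
\]
For any controlled process $X_s=x+\int_0^sv\,d\beta$, It\^o's formula shows that $\bar H(T-s/\rho,X_s)$ is a supermartingale on $[0,\rho T]$. Since $\bar H(0,\cdot)\geq h$,
\begin{equation}
\label{eq.compare}
u(\rho T,x)\leq\bar H(T,x).
\end{equation}

\bigskip
\noindent\textbf{Step 4:} Remove the smoothing.

\medskip
Fix $x$ and set $R^2=\sqrt T/(4d)$. Write $N=N_T$, $u_0=u(T,x)$ and $\delta=u_0-H_T(x)$. We may assume $\delta\geq0$. By \eqref{eq.time},
\begin{equation}
\label{eq.a}
u(\rho T,x)\geq u_0-\frac{\kappa\sqrt T}{24R^2}=u_0-\frac{\kappa d}6.
\end{equation}

Let $e_1,\dots,e_d$ be orthonormal for $|\cdot|$. Each $e_i/\sqrt d$ belongs to $B$, and holding these controls in turn, each for time $4R^2d$, produces the law of $2RZ$. The total time is $d\sqrt T$. By \eqref{eq.dpp}, $\E\,u(k,x+2RZ)\leq u(k+d\sqrt T,x)$. Convexity of $H_k$ and \eqref{eq.Hu} then give
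\begin{equation}
\label{eq.b}
\begin{aligned}
\bar H(T,x)&\leq\tfrac12\E H_N(x)+\tfrac12\E H_N(x+2RZ)\\
&\leq\tfrac12\E H_N(x)+\tfrac12\E\,u(N+d\sqrt T,x)+\tfrac\kappa2.
\end{aligned}
\end{equation}

We use three facts. First, $\sqrt\tau-\sqrt T\leq(\tau-T)/(2\sqrt T)$. Second, $\E(N-T)_+=\frac12\E|N-T|\leq\sqrt T/2$. Third, a Poisson variable with integer mean $T$ satisfies $\Pr(N\leq T)\geq1/2$ \citep{Teicher}. The first two facts and \eqref{eq.time} imply
\[
\E\,u(N+d\sqrt T,x)\leq u_0+\kappa\big(\tfrac14+\tfrac d2\big).
\]
If $N\leq T$, then $H_N(x)\leq H_T(x)=u_0-\delta$. If $N>T$, then $H_N(x)\leq u_0+\kappa+\kappa(\sqrt N-\sqrt T)$ by \eqref{eq.Hu}. Hence
\[
\E H_N(x)\leq u_0-\tfrac\delta2+\tfrac{3\kappa}4.
\]
Substitute these two bounds into \eqref{eq.b} and compare with \eqref{eq.compare} and \eqref{eq.a}:
\[
-\frac{\kappa d}6\leq-\frac\delta4+\kappa+\frac{\kappa d}4.
\]
Therefore $\delta\leq\kappa(4+5d/3)\leq\kappa(2d+4)$, which proves Lemma~\ref{lemma.coins}.

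\bigskip
\noindent\textbf{Step 5:} Construct a martingale with large variation.

\medskip
Let $\epsilon_1,\dots,\epsilon_T$ be independent fair signs. A \textit{plan} consists of vectors $v_t\in B$ depending on $\epsilon_1,\dots,\epsilon_{t-1}$, and a point $\mu\in K$ depending on all the signs. The set
\[
\mathcal C=\Big\{\Big(\E\mu,\ \E\big\langle\textstyle\sum_t\epsilon_tv_t,\mu\big\rangle\Big):\text{all plans}\Big\}
\]
is compact and contains $K\times\{0\}$. By \eqref{eq.H}, the maximum of $\ip xq+r$ over $(q,r)\in\mathcal C$ is $H_T(x)$. The function
\[
r^*(p)=\max\{r:(p,r)\in\operatorname{conv}\mathcal C\}
\]
is concave and upper semicontinuous. Lemma~\ref{lemma.coins} and \eqref{eq.dual} thus give
\[
r^*(p)=\inf_x\big[H_T(x)-\ip xp\big]\geq\sqrt T\,W(p)-(2d+4)\kappa.
\]
The value $r^*(p)$ is attained by a finite lottery $J$ over plans, independent of the signs. Put $\mu_0=p$ and $\mu_t=\E[\mu\mid J,\epsilon_1,\dots,\epsilon_t]$ for $t\geq1$. This is a $K$-valued martingale, and
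\[
\E\ip{\epsilon_tv_t}\mu=\E\ip{\epsilon_tv_t}{\mu_t-\mu_{t-1}}\leq\E\|\mu_t-\mu_{t-1}\|.
\]
Summing over $t$,
\begin{equation}
\label{eq.Slower}
S_T(p)\geq\sqrt T\,W(p)-(2d+4)\kappa.
\end{equation}

\bigskip
\noindent\textbf{Step 6:} Minimality.

\medskip
For any admissible $w$, compare \eqref{eq.Supper} with \eqref{eq.Slower}, divide by $\sqrt T$, and let $T\to\infty$. This gives $W\leq w$ and completes the proof of Lemma~\ref{lemma.envelope}.

\subsection{Proof of Propositions \ref{prop.regret} and \ref{prop.variation}}
\label{app.main}

The upper bounds are \eqref{eq.regretupper} and \eqref{eq.Supper} with $w=W$. Against the optimal fair-coin adversary, every learner has expected regret $H_T(0)$. Since $u(T,0)=\kappa\sqrt T$, Lemma~\ref{lemma.coins} gives the lower bound on $\Reg_T$. The lower bound on $S_T$ and the martingale that meets it come from Step 5 of Appendix~\ref{app.envelope}.

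\subsection{Proof of Proposition \ref{prop.euclid}}
\label{app.euclid}

\noindent\textbf{Step 1:} A recursion that bounds both problems from below.

\medskip
Here $B$ is the Euclidean unit ball. Set $V_0=0$. Given $V_{t-1}$, let $Q_t$ be the concave envelope on $K\times B$ of
\[
(p,\theta)\mapsto\ip\theta p+V_{t-1}(p),
\]
and put $V_t(p)=Q_t(p,0)$. By induction and compactness, these functions are bounded and upper semicontinuous, the envelopes are attained by finite lotteries, and $V_t\geq0$.

Following the optimal lotteries from $p$ produces a martingale $\mu_t$ and vectors $\theta_t\in B$ with conditional mean zero, such that
\[
V_T(p)=\sum_t\E\ip{\theta_t}{\mu_t-\mu_{t-1}}=\E\Big\langle\sum_t\theta_t,\mu_T\Big\rangle.
\]
The first expression is at most $S_T(p)$. The second is at most $\E\,h(\sum_t\theta_t)$, which is every learner's expected regret against the gains $g_t=\theta_t$. Hence
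\begin{equation}
\label{eq.V}
V_T(p)\leq\min\{S_T(p),\Reg_T\}.
\end{equation}

Let $b_t=\sqrt{t+4}-2$ and $\chi_t(z)=b_tz+z\log(z/\kappa)$, with $\chi_t(0)=0$. I prove by induction that $V_t\geq\chi_t\circ W$. The case $t=0$ holds because $W\leq\kappa$. Assume the claim for $t-1$, and let $c=b_t-b_{t-1}\in(0,1)$. With $\sigma=\sqrt{t+4}$ we have $2c\sigma=1+c^2$. Thus
\[
(1+2c)(\sigma-1)=\sigma+c^2-2c\leq\sigma-\frac c2=\frac1{2c},
\]
which can be written as
\begin{equation}
\label{eq.c}
(2c+4c^2)(b_t+1)\leq1.
\end{equation}

\bigskip
\noindent\textbf{Step 2:} Construct a competitor to the envelope.

\medskip
For $z\geq0$ and $\theta\in B$, define
\[
G(z,\theta)=\chi_{t-1}(z)+cz(1-\|\theta\|^2).
\]
As a function of $z$, $G$ is convex, vanishes at $0$, is negative just above $0$, and tends to infinity. For each $r\geq0$, the equation $G(z,\theta)=r$ therefore has a unique positive root $\omega(r,\theta)$, and $G(z,\theta)\leq r$ if and only if $z\leq\omega(r,\theta)$. At the root, $G_z=G/z+1\geq1$. So $\omega$ is smooth and increasing in $r$. Define
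\[
A(p,\theta)=Q_t(p,\theta)-\ip\theta p,\qquad
\tilde w(p)=\inf_{\theta\in B}\ \min\big\{W(p),\ \omega(A(p,\theta),\theta)\big\}.
\]
This is well defined because
\begin{equation}
\label{eq.A}
A(p,\theta)\geq V_{t-1}(p)\geq\max\{0,\chi_{t-1}(W(p))\}.
\end{equation}
The function $\tilde w$ is nonnegative and, as an infimum of upper semicontinuous functions, upper semicontinuous.

Fix a segment in $K$. I claim that the minimum inside the definition of $\tilde w$ is jointly lower semicontinuous on the product of this segment and $B$. Where $\|\theta\|<1$, this holds because a finite concave function is lower semicontinuous on a polytope \citep[Theorem~10.2]{Rockafellar}. Where $\|\theta\|=1$, use \eqref{eq.A}. It bounds the minimum from below by the continuous function
\[
\min\big\{W(p),\ \omega(\max\{0,\chi_{t-1}(W(p))\},\theta)\big\},
\]
which equals $W(p)$ when $\|\theta\|=1$. The claim follows. Consequently, the infimum defining $\tilde w$ is attained, and every section of $\tilde w$ is lower semicontinuous. Moreover, if $\tilde w(p)<W(p)$, any minimizer has $\|\theta\|<1$.

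\bigskip
\noindent\textbf{Step 3:} The competitor is admissible.

\medskip
It suffices to check condition (c) of Lemma~\ref{lem.local} at an interior point $p$ of a segment with unit direction $\xi$. If $\tilde w(p)=W(p)$, the condition is inherited from $W$, because $\tilde w\leq W$.

Otherwise, let $\theta$ be a minimizer, and put
\[
z=\tilde w(p)\in(0,\kappa),\qquad \alpha=\frac1{z(2c+4c^2)}.
\]
The line $(p+s\xi,\theta+s\alpha\xi)$ stays in $K\times B$ for small $|s|$, and $Q_t$ is concave along it. Hence there is a number $\eta$ such that, for small $|s|$,
\[
A(p+s\xi,\theta+s\alpha\xi)\leq r(s)\equiv A(p,\theta)+\eta s-\alpha s^2.
\]
The smooth function $y(s)=\omega(r(s),\theta+s\alpha\xi)$ then lies above $\tilde w(p+s\xi)$, with equality at $s=0$. Differentiate $G(y(s),\theta+s\alpha\xi)=r(s)$ twice at $s=0$, using $G_{zz}=1/z$:
\begin{align*}
G_z\,y''&=-2\alpha+2cz\alpha^2+4c\alpha\ip\theta\xi\,y'-\frac{(y')^2}z\\
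&\leq-2\alpha+(2c+4c^2)z\alpha^2=-\frac1{z(2c+4c^2)}.
\end{align*}
Since $z\leq\kappa$, we have $0<G_z\leq b_{t-1}+1+c=b_t+1$. By \eqref{eq.c}, $y''(0)\leq-1/z$. This verifies condition (c), so $\tilde w$ is admissible.

\bigskip
\noindent\textbf{Step 4:} Apply minimality.

\medskip
Lemma~\ref{lemma.envelope} gives $W\leq\tilde w$. Taking $\theta=0$ yields $W(p)\leq\omega(V_t(p),0)$, or equivalently
\[
V_t(p)\geq G(W(p),0)=\chi_t(W(p)).
\]
The induction is complete. The bounds on $S_T$ now follow from \eqref{eq.V} and the inequality $2z+z\log(\kappa/z)\leq2\kappa$ on $[0,\kappa]$. The bound on $\Reg_T$ follows by choosing $p$ with $W(p)=\kappa$.

\subsection{Proof of Proposition \ref{prop.single}}
\label{app.single}

Let $a_k=\sqrt k+\gamma^{-1/2}$ and $\psi(z)=a_k\kappa^\gamma z^{1-\gamma}/(1-\gamma)$. On $(0,\kappa]$ we have $\psi'\geq a_k$ and $\psi''\leq-\gamma a_k/z$. Since $\gamma a_k\geq\sqrt\gamma$,
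\[
2a_k-\frac1{8\gamma a_k}\geq2\sqrt k+\frac{15}{8\sqrt\gamma}\geq2\sqrt k+1.
\]
The last term in Lemma~\ref{lemma.step} is therefore at most
\[
(a_{k+1}-a_k)W(p)\leq(a_{k+1}-a_k)\Omega(p).
\]
Thus \eqref{eq.step} and \eqref{eq.potential} hold with $f_k=a_k\Omega$. Summing as in \eqref{eq.regretupper} bounds regret by $a_T\max_K\Omega=\kappa(\sqrt T+\gamma^{-1/2})/(1-\gamma)$.

\end{document}
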